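\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\td}{\,\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Gaussian free field for quasi-periodic dimers at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the dimer model on the hexagonal lattice with edge weights $a_j(\theta+\alpha\cdot x)$, where $a_0,a_1,a_2$ are arbitrary positive real analytic functions on the circle. For almost every frequency $\alpha$, almost every slope and every phase $\theta$, we construct a Gibbs measure of that slope and prove that its height function converges to the Gaussian free field. No quantity is assumed to be small. We also obtain an almost linear T-graph for these weights, and a quenched invariance principle for its random walk.

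The main step is to show that the Kasteleyn matrix has analytic Bloch waves. For Schr\"odinger operators a strong quasi-periodic modulation destroys such waves. Here the positivity of the weights prevents this: it forces the Aubry dual of the Kasteleyn matrix to be localised at every coupling.
\end{abstract}

\maketitle

\section{Introduction}

T-graphs were introduced in \cite{KS} and used in \cite{Ken08} to translate questions on lozenge tilings into questions on a balanced random walk. For constant weights they are built from two explicit plane waves in the kernel of the Kasteleyn matrix, and Laslier \cite{Las} proved that their random walk converges to Brownian motion. The goal behind this line of work is universality: the height function of a planar dimer model should converge to the Gaussian free field for a wide range of microscopic weights. The results of \cite{BLR,CLR} reduce this, under suitable boundary hypotheses, to geometric properties of a T-graph or of the related t-embedding \cite{KLRR}. It remains to produce such a graph from the weights. This is understood for periodic weights \cite{KOS} and for explicitly solvable families, namely isoradial weights \cite{dT} and Fock's weights \cite{BCdT,BBS}. The latter are quasi-periodic, but they are defined from their spectral data. For independent random weights the free field is expected to give way to a glassy phase \cite{PRL,DVP}.

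General quasi-periodic weights lie between these cases. The Harris--Luck criterion predicts that a weak modulation is irrelevant, and Gallone and Mastropietro \cite{GM} proved this for the planar Ising model by a renormalisation group expansion. Neither the criterion nor the expansion says anything about strong modulations, for which the example of Aubry and Andr\'e \cite{AA} suggests a transition to a localised phase.

We prove that for dimers with one phase variable there is no such transition. Let the weights be any positive analytic functions of $\theta+\alpha\cdot x\in\R/\Z$. For almost every $\alpha$ and almost every slope, we find the asymptotics of the inverse Kasteleyn matrix, show that the height function converges to the Gaussian free field with the universal normalisation, and extend the invariance principle of \cite{Las} (Theorem \ref{thm:main}). To our knowledge this is the first such result for quasi-periodic dimer weights that are not explicitly solvable.

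The argument starts from a simple observation. Adding $i\varepsilon$ to the phase changes the modulus of a positive weight only at order $\varepsilon^2$. Since the Kasteleyn determinant is a sum of positive terms, its growth rate also increases by at most $C\varepsilon^2$. In the language of \cite{Avi}, the acceleration vanishes. For Schr\"odinger operators, vanishing acceleration is known to go with localisation of the dual operator, and hence with Bloch waves; see \cite{AJ} and especially \cite{HS}. Our dual operator has infinite range and is not self-adjoint, so we prove what we need directly, following the scheme of Bourgain and Goldstein \cite{BG} with Gram determinants in place of Green's functions. Planarity then shows that the Bloch waves never degenerate, and an area identity turns the Kasteleyn matrix into an elliptic operator.

Section \ref{sec:model} defines the model and states the theorem. Section \ref{sec:bloch} constructs the Bloch waves, and Section \ref{sec:geometry} describes the geometry they define. In Section \ref{sec:inverse} we invert the Kasteleyn matrix, build the Gibbs measures and identify their slopes. The two central limit theorems are proved in Section \ref{sec:clt}.

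\section{Quasi-periodic dimers}\label{sec:model}

\subsection{Hexagonal lattice}

\begin{notation}
Let $e_1,e_2$ be the standard basis of $\Z^2$ and let $e_0=0$. For each $x\in\Z^2$ there is a white vertex $x$ and a black vertex $x$. For $j\in\{0,1,2\}$, the edge $(x,j)$, of type $j$, joins the white vertex $x$ to the black vertex $x+e_j$. The face $x$ is the hexagon whose white vertices are $x,x+e_1,x+e_2$.
\end{notation}

A \emph{flow} is a function $\eta_j(x)$ on edges whose sum around each vertex vanishes. It has a primitive $P$ on faces, defined up to a constant by
\[
P(x)-P(x-e_1)=\eta_2(x),\qquad P(x)-P(x-e_2)=-\eta_1(x).
\]
The increment of $P$ along a path of faces is a sum of terms $\pm\eta$ over the crossed edges, with signs depending only on the path. The \emph{height function} $h$ of a dimer cover $\mathcal D$ is the primitive of $1_{(x,j)\in\mathcal D}-\frac13$ with $h(0)=0$.

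\subsection{Weights and Bloch waves}

\begin{notation}
Let $\T=\R/\Z$ and let $\|t\|$ be the distance from $t$ to $\Z$. We fix real analytic functions $a_0,a_1,a_2:\T\to(0,\infty)$. Given a frequency $\alpha\in\T^2$, a phase $\theta\in\T$ and a field $B\in\R^2$, the edge $(x,j)$ has weight
\[
K_j(x)=e^{B_j}a_j(\theta+\alpha\cdot x).
\]
Here and below $B_0=\alpha_0=k_0=0$. The Kasteleyn matrix is $(Kf)(x)=\sum_jK_j(x)f(x+e_j)$. Unless stated otherwise, $1,\alpha_1,\alpha_2$ are rationally independent.
\end{notation}

A Gibbs measure is a law on dimer covers under which, given the cover outside a finite region, each completion has probability proportional to the product of its weights. This notion does not depend on $B$. The measure has \emph{slope} $s$ if, for $j=1,2$, the average over large boxes of the probability of $(x,j)$ tends to $s_j$. Slopes lie in the triangle $\mathcal N=\{s_1,s_2\ge0,\ s_1+s_2\le1\}$.

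\begin{definition}
A right, respectively left, \emph{Bloch wave} of momentum $k\in\T^2$ is a non-zero solution of $K\Psi=0$, respectively $K^T\Psi^*=0$, of the form
\[
\Psi(x)=e^{2\pi ik\cdot x}\psi(\theta+\alpha\cdot x),\qquad \Psi^*(x)=e^{-2\pi ik\cdot x}\psi^*(\theta+\alpha\cdot x),
\]
where the amplitudes $\psi,\psi^*:\T\to\C$ are analytic and do not depend on $\theta$.
\end{definition}

\subsection{The random walk and the main theorem}

Suppose that $\Psi,\Psi^*$ are Bloch waves with nowhere vanishing amplitudes. Take $|\lambda|=1$ such that $g=\Re(\lambda\Psi^*)$ has no zero, which excludes countably many $\lambda$. The \emph{T-graph} is the primitive $\Gamma$ of the flow $g(x)K_j(x)\Psi(x+e_j)$. For constant $a_j$ this is the construction of \cite{Ken08,Las}.

The three faces around a black vertex are sent by $\Gamma$ to three distinct points of a segment. In our setting each face $v$ will be the middle point of exactly one such segment. If $v^\pm$ are its ends, the walk $X_t$ jumps from $v$ to $v^\pm$ at rate
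\[
|\Gamma(v^\pm)-\Gamma(v)|^{-1}\,|\Gamma(v^+)-\Gamma(v^-)|^{-1}.
\]
Then $\Gamma(X_t)$ and $|\Gamma(X_t)|^2-t$ are martingales. This is the walk of \cite{Las} up to a time change.

\begin{theorem}\label{thm:main}
Let $a_0,a_1,a_2$ be positive real analytic functions on $\T$. For almost every $\alpha\in\T^2$ and almost every $s\in\mathcal N$, there exist a field $B$, Bloch waves $\Psi,\Psi^*$ with the same momentum and nowhere vanishing amplitudes, an $\R$-linear bijection $\ell:\R^2\to\C$ and $\gamma>0$ such that the following holds for every $\theta$.
\begin{enumerate}
\item There is a unique matrix $G$ with $KG=\mathrm{Id}$ and $G(x,y)\to0$ as $x\to\infty$ for each $y$. Uniformly in $\theta$,
\begin{equation}\label{eq:G}
G(x,y)=-\frac1\pi\Im\frac{\Psi(x)\Psi^*(y)}{\ell(x-y)}+O(|x-y|^{-1-\gamma}).
\end{equation}
\item There is a Gibbs measure $\mu_\theta$ of slope $s$ such that, for distinct edges,
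\begin{equation}\label{eq:det}
\mu_\theta\bigl((x_1,j_1),\dots,(x_n,j_n)\in\mathcal D\bigr)=\det\bigl[K_{j_p}(x_p)\,G(x_p+e_{j_p},x_q)\bigr]_{p,q\le n}.
\end{equation}
\item Under $\mu_\theta$ the height function converges to the Gaussian free field. Precisely, for real $\varphi\in C_c^\infty(\R^2)$ with $\int\varphi=0$, the variable $R^{-2}\sum_x\varphi(x/R)(h(x)-\E h(x))$ converges as $R\to\infty$, in law and in moments, to a centred Gaussian of variance
\[
-\frac1{2\pi^2}\iint\varphi(x)\varphi(y)\log|\ell(x-y)|\td x\td y .
\]
\item For every $\lambda$ as above, $\Gamma-\lambda\ell/2$ is bounded, the walk is well defined, and from any starting point $(\Gamma(X_{Rt})/\sqrt R)_{t\ge0}$ converges in law to a Brownian motion of covariance $\frac12\mathrm{Id}$.
\end{enumerate}
\end{theorem}

\begin{remark}
The proof also describes almost every field. Either $K$ is invertible on $\ell^2(\Z^2)$, or (1)--(4) hold with $s=\nabla F(B)$, where $F$ is the free energy of Section \ref{sec:free}. We do not prove that $\mu_\theta$ is the only Gibbs measure of its slope. It is essential in Section \ref{sec:decay} that the phase be one-dimensional, and we make no claim about weights depending on several phases.
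\end{remark}

\section{Bloch waves}\label{sec:bloch}

\begin{proposition}\label{prop:bloch}
For almost every $(\alpha,B)$, either $K$ is invertible on $\ell^2(\Z^2)$ for all $\theta$, or there are a right and a left Bloch wave. In the second case the momentum $k$ of each wave satisfies, for some $c,C>0$,
\begin{equation}\label{eq:dio}
k_1\notin\Q+\Q\alpha_1,\qquad \|2k_1-n\alpha_1\|\ge c(1+|n|)^{-C}\quad(n\in\Z).
\end{equation}
\end{proposition}

\subsection{Duality and free energy}\label{sec:free}

Fix $\rho>0$ such that $|\hat a_j(n)|\le Ce^{-2\rho|n|}$ and each $\log a_j$ is analytic near the strip $|\Im t|\le\rho/2\pi$. On functions $e^{2\pi ik\cdot x}\psi(\theta+\alpha\cdot x)$, the matrix $K$ acts on the Fourier coefficients of $\psi$ by the \emph{dual matrix}
\[
H(k)_{mn}=\sum_je^{B_j+2\pi i(k_j+n\alpha_j)}\,\hat a_j(m-n),\qquad m,n\in\Z .
\]
Note that $H(k+\alpha)_{mn}=H(k)_{m+1,n+1}$. Right and left Bloch waves correspond to exponentially decaying null vectors of $H(k)$ and of $H(k)^T$. For $|\varepsilon|\le\rho/2\pi$, let $K^\varepsilon$ be obtained from $K$ by replacing $\theta$ with $\theta+i\varepsilon$. Its dual is $H^\varepsilon_{mn}=e^{-2\pi\varepsilon(m-n)}H_{mn}$.

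Let $S$ be any of $K^\varepsilon K^{\varepsilon*}$, $K^{\varepsilon*}K^\varepsilon$, $H^\varepsilon H^{\varepsilon*}$, $H^{\varepsilon*}H^\varepsilon$. The average of $(S^p)_{00}$ over $\theta$, or over $k$, is the same sum over closed walks in $\Z^2$ in all four cases. Hence the four operators have the same averaged spectral measure $\nu_\varepsilon$. We set
\[
F_\varepsilon=\frac12\int\log t\td\nu_\varepsilon(t),\qquad F=F(B)=F_0 .
\]
Write $S_\Lambda$ for the compression of $S$ to a square or an interval $\Lambda$. Unique ergodicity and polynomial approximation give, for $\tau>0$ and uniformly in $\theta$ or $k$,
\begin{equation}\label{eq:szego}
|\Lambda|^{-1}\log\det(S_\Lambda+\tau^2)\longrightarrow\int\log(t+\tau^2)\td\nu_\varepsilon(t)\qquad(|\Lambda|\to\infty).
\end{equation}
Jensen's inequality, applied to each eigenvector of $S_\Lambda$, gives for every $\Lambda$
\begin{equation}\label{eq:jensen}
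\int\log\det S_\Lambda\ge2|\Lambda|F_\varepsilon ,
\end{equation}
where the integral is over $\theta$ or $k$.

\begin{lemma}\label{lem:sub}
$F$ is convex and $F(B)-\max(0,B_1,B_2)$ is bounded, uniformly in $\alpha$. There is $C_0$, depending only on the $a_j$, such that
\[
F_\varepsilon\le F+C_0\varepsilon^2\qquad(|\varepsilon|\le\rho/2\pi).
\]
\end{lemma}

\begin{proof}
For a square $\Lambda$ of white vertices, let $Z_\Lambda$ be the total weight of the matchings of $\Lambda$ into its set of black neighbours. As $\log a_j$ is real on the real axis, $|a_j(t+i\varepsilon)|\le e^{C_0\varepsilon^2}a_j(t)$. The Cauchy--Binet formula gives
\[
\det\bigl((K^\varepsilon K^{\varepsilon*})_\Lambda\bigr)^{1/2}\le\sum_{|J|=|\Lambda|}|\det K^\varepsilon_{\Lambda,J}|\le e^{C_0\varepsilon^2|\Lambda|}Z_\Lambda .
\]
By \eqref{eq:jensen}, $F_\varepsilon\le C_0\varepsilon^2+|\Lambda|^{-1}\int\log Z_\Lambda\td\theta$. It is therefore enough to prove that $\limsup|\Lambda|^{-1}\log Z_\Lambda\le F$ uniformly in $\theta$, along some sequence of squares. Indeed $F$ is then the limit of $|\Lambda|^{-1}\int\log Z_\Lambda\td\theta$, which also gives the first two claims.

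Let $\Lambda$ have side $R$ and cut it into squares $Q$ of side $r$. Call a black vertex interior to $Q$ if its three neighbours are in $Q$. A matching of $\Lambda$ leaves exactly $2R$ black neighbours unmatched, so all but $2R$ of the squares have all their interior vertices matched. The choice of the exceptional squares, and the matchings on them, contribute a factor $e^{o(R^2)}$.

For any other $Q$, the set $J$ of black vertices matched to $Q$ is one of at most $2^{4r}$ sets containing all interior vertices. Two matchings of $Q$ onto $J$ differ by cycles whose enclosed vertices are matched among themselves. On the hexagonal lattice such cycles have length $2$ modulo $4$, so all terms of $\det K_{Q,J}$ have the same sign. The total weight on $Q$ is thus at most
\[
\sum_J|\det K_{Q,J}|\le2^{4r}\det\bigl((KK^*)_Q+\tau^2\bigr)^{1/2}.
\]
We conclude by \eqref{eq:szego}, letting $R\to\infty$, then $r\to\infty$, then $\tau\to0$.
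\end{proof}

\subsection{Core of the proof}

We fix $A$ and consider $B\in[-A,A]^2$; constants may depend on $A$. We also fix $0<\varepsilon\le\rho/2\pi$ with $2C_0\varepsilon\le1$, and put $\delta=\varepsilon/8$.

\begin{notation}
Let $N$ be large, $I=[-N,N]\cap\Z$ and $R=\lfloor\sqrt N\rfloor$. Let $W(H)$ be the norm of the exterior product of the rows of $H$ indexed by $I$, so that
\[
W(H)^2=\det(HH^*)_I=\sum_{J\subset\Z,\ |J|=|I|}|\det H_{I,J}|^2 .
\]
Choose $L$ larger than $10(1+|F|)$ for all $B$ and $\alpha$ under consideration. Let $H^{(N)}$ be $H$ with the entries $|m-n|>L'N$ set to zero, where the constant $L'$ is so large that $|W(H)-W(H^{(N)})|\le e^{-LN/2}$. Define
\[
u_N(B,k)=\frac1{2|I|}\log\bigl(W(H^{(N)}(k))^2+e^{-LN}\bigr),\qquad v_N(B,k)=\frac1{2R+1}\sum_{|j|\le R}u_N(B,k+j\alpha).
\]
We say that $k$ is \emph{$N$-resonant} if $v_N(B,k)<\max_{k'}v_N(B,k')-2\delta$. Finally $\mathrm{DC}_N$ is the set of $\alpha$ such that $\|n\cdot\alpha\|\ge|n|^{-3}/\log N$ for all $n\in\Z^2$ with $0<|n|\le N$. Almost every $\alpha$ lies in $\mathrm{DC}_N$ for all large $N$.
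\end{notation}

The proposition follows from three lemmas, proved in the next subsections.

\begin{lemma}\label{lem:decay}
There are $c,\gamma_0>0$ such that the following holds for $N\ge N_0(\alpha,B)$. If $k$ is not $N$-resonant and $\xi$ is a solution of $H(k)\xi=0$ of at most linear growth, then
\[
|\xi(0)|\le e^{-cN}\sup_ne^{-\gamma_0|n|}|\xi(n)| .
\]
\end{lemma}

\begin{lemma}\label{lem:ldt}
For $N$ large, $\alpha\in\mathrm{DC}_N$ and every $k_1\in\T$, the set of $B$ such that $(k_1,k_2)$ is $N$-resonant for some $k_2$ has measure at most $\exp(-N^{1/200})$.
\end{lemma}

\begin{lemma}\label{lem:elim}
There are constants $p,q$ such that the following holds for almost every $(\alpha,B)$. If $|n|$ is large enough and $N=\lfloor|n|^{1/p}\rfloor$, there are no $N$-resonant $k,k'$ with $\|k_1-k_1'-n\alpha_1\|\le N^{-q}$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:bloch}]
If $0\notin\operatorname{supp}\nu_0$, then $KK^*$ and $K^*K$ are bounded below for almost every $\theta$, hence for every $\theta$ by continuity, and $K$ is invertible.

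Otherwise, for each $\tau>0$ there are $k$ and a unit vector $\xi\in\ell^2(\Z)$ with $\|H(k)\xi\|\le\tau$. Summing over $n$ shows that some $n$ satisfies
\[
\sum_m\frac{|\xi(m)|^2+\tau^{-2}|(H(k)\xi)(m)|^2}{1+|m-n|^2}\le C|\xi(n)|^2 .
\]
Shift $n$ to the origin, divide by $\xi(n)$, and let $\tau\to0$ along a subsequence. We obtain $k$ and $\xi$ with
\[
H(k)\xi=0,\qquad\xi(0)=1,\qquad|\xi(m)|\le C(1+|m|).
\]
By Lemma \ref{lem:decay}, $k$ is $N$-resonant for all large $N$. So is $-k$, because $\overline{\xi(-\,\cdot)}$ is a null vector of $H(-k)$.

Lemma \ref{lem:elim} now shows that, for $|n|\ge n_0$, the point $k+n\alpha$ is not $\lfloor|n|^{1/p}\rfloor$-resonant. Applying Lemma \ref{lem:decay} to $\xi(n+\cdot)$ and increasing $n_0$, we get
\[
|\xi(n)|\le\tfrac12\sup_me^{-\gamma_0|m-n|}|\xi(m)|\qquad(|n|\ge n_0).
\]
For $t>0$ let $w(n)=\exp(\gamma_0t-\gamma_0\bigl||n|-t\bigr|)$. Since $\log w$ is $\gamma_0$-Lipschitz, the finite supremum of $w|\xi|$ is attained on $|n|<n_0$. Letting $t\to\infty$ gives $|\xi(n)|\le Ce^{-\gamma_0|n|}$, and so a right Bloch wave.

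By Lemma \ref{lem:ldt} and the Borel--Cantelli lemma, for almost every $B$ no point with $k_1$ in the countable set $\Q+\Q\alpha_1$ is resonant for all large $N$. This is the first half of \eqref{eq:dio}. The second half follows from it for bounded $n$, and from Lemma \ref{lem:elim} applied to $k$ and $-k$ for large $n$.

The three lemmas use only the decay and shift covariance of $H$, the form of its dependence on $(\alpha,B,k)$, and \eqref{eq:szego}, \eqref{eq:jensen} and Lemma \ref{lem:sub}. All of these hold equally for $H^T$, which gives the left wave.
\end{proof}

\subsection{Decay away from resonances}\label{sec:decay}

\begin{proof}[Proof of Lemma \ref{lem:decay}]
By \eqref{eq:jensen}, $\max v_N\ge\int u_N\td k\ge F-o(1)$. If $k$ is not resonant, some $|j|\le R$ therefore has $u_N(B,k+j\alpha)\ge F-3\delta$. The matrix $H=H(k+j\alpha)$ then satisfies
\begin{equation}\label{eq:lower}
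W(H)\ge e^{|I|(F-4\delta)} .
\end{equation}
It annihilates $\xi(j+\cdot)$, and we must bound this vector at $n_0=-j$. Let $r$ be the component of $\delta_{n_0}$ orthogonal to the rows of $H$ indexed by $I$. Taking the exterior product of $\delta_{n_0}$ with these rows gives
\[
\|r\|_2^2\,W(H)^2=\sum_{J\not\ni n_0}|\det H_{I,J}|^2 .
\]
Every $J$ in this sum satisfies $\sum_{n\in J}|n|-\sum_{m\in I}|m|\ge N+1-|n_0|\ge N/2$. Hence, with $\tilde H_{mn}=e^{2\pi\varepsilon(|n|-|m|)}H_{mn}$,
\begin{equation}\label{eq:gain}
\|r\|_2\,W(H)\le e^{-\pi\varepsilon N}W(\tilde H).
\end{equation}

Split $I$ into $I_+=I\cap[0,\infty)$ and $I_-=I\setminus I_+$. Then $W(\tilde H)$ is at most the product of the norms of the exterior products over $I_+$ and over $I_-$. For $m\in I_\pm$, row $m$ of $\tilde H$ is $P_m+E_m$, where $P_m$ is row $m$ of $H^{\pm\varepsilon}$ and $\|E_m\|\le Ce^{-\rho|m|}$. Let $S$ be the Gram matrix of $(P_m)_{m\in I_\pm}$. Schur complements of $S+\tau^2$ are at least $\tau^2$, so for $U\subset I_\pm$ the exterior product of the $P_m$, $m\notin U$, has norm at most $\tau^{-|U|}\det(S+\tau^2)^{1/2}$. Expanding,
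\[
\Bigl\|\bigwedge_{m\in I_\pm}(P_m+E_m)\Bigr\|\le\det(S+\tau^2)^{1/2}\prod_m\bigl(1+\|E_m\|/\tau\bigr)\le e^{C/\tau}\det(S+\tau^2)^{1/2}.
\]
Since $\tau$ is arbitrary, \eqref{eq:szego} and Lemma \ref{lem:sub} give $W(\tilde H)\le\exp(|I|(F+C_0\varepsilon^2)+o(N))$, uniformly in $k$. Together with \eqref{eq:lower} and \eqref{eq:gain} this yields
\[
\|r\|_2\le\exp\bigl((-\pi\varepsilon+2C_0\varepsilon^2+8\delta+o(1))N\bigr)\le e^{-\varepsilon N}.
\]

The vector $\delta_{n_0}-r$ has norm at most $1$ and is a combination of the rows indexed by $I$. By \eqref{eq:lower} the least singular value of this family is at least $C^{-N}$, so the coefficients are at most $C^N$. Hence $|r(n)|\le e^{-\rho|n|}$ for $|n|>C'N$, with $C'$ a constant. For $\gamma_0=\min(\rho/2,\varepsilon/2C')$ we get $\sum_n|r(n)|e^{\gamma_0|n-n_0|}\le e^{-cN}$. Finally $\xi(0)=\sum_nr(n)\xi(j+n)$, because each row annihilates $\xi(j+\cdot)$.
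\end{proof}

\subsection{Large deviations}

We use Cartan's estimate \cite[Lecture 11]{Lev} in the following form. Let $v\le M$ be subharmonic in a disc of radius $8r$, with value at least $M-\Delta$ at the centre. For $t$ large, the part of the concentric disc of radius $2r$ where $v<M-t\Delta$ is covered by discs whose radii sum to at most $re^{-ct}$, with $c>0$ absolute.

\begin{proof}[Proof of Lemma \ref{lem:ldt}]
The minors of $H^{(N)}$ are holomorphic in $z_j=B_j+2\pi ik_j$. So $u_N$ and $v_N$ are plurisubharmonic in $(z_1,z_2)$, and they are bounded uniformly in $N$ for bounded $B$. Their common mean $m(B)$ over $k$ is convex, hence Lipschitz.

Let $\kappa=N^{-1/15}$. By the sub-mean inequality, $u_N$ is at most its convolution with a mollifier of width $\kappa$ that is radial in each $z_j$. This convolution has mean at most $m(B)+C\kappa$ in $k$, and its other Fourier coefficients are $O(\kappa^{-6}|n|^{-6})$. Averaging over $j$ multiplies the $n$-th coefficient by at most $\min(1,C/(R\|n\cdot\alpha\|))$. As $\alpha\in\mathrm{DC}_N$,
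\begin{equation}\label{eq:upper}
v_N\le m(B)+C\kappa+C\kappa^{-6}R^{-1}\log N\le m(B)+C\kappa .
\end{equation}
In particular $v_N<m(B)-\delta$ at resonant points.

Let $r=\kappa^{1/3}$ and take a polydisc of radius $r$ whose centre has field $B^0$. The function $m(B^0)+C\kappa-v_N(B^0,\cdot)$ is non-negative with integral $C\kappa$. So the polydisc contains a point $z^0$ where $v_N\ge m(B^0)-C\kappa/r^2=m(B^0)-Cr$. By \eqref{eq:upper}, $v_N\le m(B^0)+Cr$ on the polydisc ten times larger.

Apply Cartan's estimate with $t=r^{-1/3}$, first to $v_N(\cdot,z_2^0)$ and then to $v_N(z_1,\cdot)$. We get $v_N\ge m(B^0)-Cr^{1/3}>m(B)-\delta$ in the polydisc, unless $z_1$ lies in a family of discs of total radius $e^{-ct}$, or $z_2$ lies in another such family depending on $z_1$. For fixed $k_1$, projecting these discs on the real axis excludes a set of $B$ of measure $O(e^{-ct})$. There are $O(r^{-3})$ polydiscs to consider and $t=N^{1/135}$, so the lemma follows.
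\end{proof}

\subsection{Elimination of double resonances}

The next fact is a version of \cite[Lemma 6.1]{BG}.

\begin{lemma}\label{lem:bg}
Let $\Sigma\subset\T^2$ be measurable, and suppose that each section $\Sigma^y=\{x:(x,y)\in\Sigma\}$ is a union of at most $D$ intervals of $[0,1)$. For an integer $M\ge1$,
\[
\bigl|\{x:(x,nx)\in\Sigma\text{ for some }M\le n\le2M\}\bigr|\le D/M+CM^{5/2}|\Sigma|^{1/2}.
\]
\end{lemma}

\begin{proof}
The left side is at most $M^{-1}\int_0^1\mathcal M(y)\td y$, where $\mathcal M(y)\le4M^2$ counts the pairs $0\le m<n$, $M\le n\le2M$, with $(y+m)/n\in\Sigma^y$. Let $t<1/2M$. If two of the points $(y+m)/n$ are within $t$ of each other, then $\|jy\|\le4M^2t$ for some $1\le j\le M$. This concerns a set of $y$ of measure at most $8M^3t$. The $y$ with $|\Sigma^y|>t$ have measure at most $|\Sigma|/t$, and all other $y$ have $\mathcal M(y)\le D$. Take $t=M^{-3/2}|\Sigma|^{1/2}$; if this is not below $1/2M$ the claim is trivial.
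\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:elim}]
The function $\exp(2|I|(2R+1)v_N)$ is a trigonometric polynomial of degree $O(N^3)$ in $(\alpha,k)$. Resonance of $k$ means that a polynomial inequality holds between its values at $k$ and at some other point. By the Milnor--Thom bound \cite{BPR}, a subset of a torus of fixed dimension defined by a fixed number of trigonometric inequalities has a number of components polynomial in their degree. The same is then true of its projections.

For fixed $(\alpha_2,B)$, let $\Sigma$ be the set of $(\alpha_1,y)$ such that $\alpha\in\mathrm{DC}_N$ and $\|k_1-k_1'-y\|\le N^{-q}$ for some $N$-resonant $k,k'$. Let $E=E(\alpha,B)$ be the set of first coordinates of resonant points. There is a constant $d$, independent of $q$, such that $E$ and all the sections $\Sigma^y$ are unions of at most $N^d$ intervals.

The section of $\Sigma$ at $\alpha_1$ is empty or equal to $E-E+[-N^{-q},N^{-q}]$, which has measure at most $2N^d|E|+2N^{2d-q}$. Lemma \ref{lem:ldt} gives $\int|E|\td B\le\exp(-N^{1/200})$ for $\alpha\in\mathrm{DC}_N$. Hence $\int|\Sigma|\td\alpha_2\td B\le CN^{2d-q}$.

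Take $p=d+2$, $q=2d+5p+4$ and $M=N^p$. By Lemma \ref{lem:bg} and the symmetry $y\to-y$, the set of $(\alpha,B)$ with $(\alpha_1,n\alpha_1)\in\Sigma$ for some $M\le|n|\le2M$ has measure $O(N^{-2})$. Since $(N+1)^p\le2N^p$ for large $N$, the Borel--Cantelli lemma concludes.
\end{proof}

\section{T-graph construction}\label{sec:geometry}

From now on $\alpha$ is Diophantine and, except in Section \ref{sec:slopes}, $B$ is a field for which the second case of Proposition \ref{prop:bloch} holds.

\subsection{Non-degeneracy of Bloch waves}

\begin{notation}
The black vertices form a triangular lattice, with \emph{up} triangles $\{x,x+e_1,x+e_2\}$ and \emph{down} triangles $\{x+e_1,x+e_2,x+e_1+e_2\}$. Each side belongs to one triangle of each kind. We orient the sides in the directions $e_1$, $e_2-e_1$ and $-e_2$, so that up triangles turn counterclockwise and down triangles clockwise. We write $z\wedge z'=\Im(\bar zz')$.
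\end{notation}

The equation $Kf=0$ is a linear relation with positive coefficients on each up triangle. The next proof counts sign changes, in the spirit of \cite{GGT}.

\begin{lemma}\label{lem:pos}
After possibly replacing $\Psi$ by $\bar\Psi$, there is $c>0$ such that $\Psi(y)\wedge\Psi(y')\ge c$ for every oriented side $yy'$ and every $\theta$. In particular $\psi$ has no zero, and on every triangle the three values of $\Psi$ satisfy a linear relation with positive coefficients.
\end{lemma}

\begin{proof}
On the up triangle at $x$, the three wedges are positive multiples of $\omega(\theta+\alpha\cdot x)$, where $\omega(t)=\psi(t)\wedge e^{2\pi ik_1}\psi(t+\alpha_1)$. If $\omega$ vanished identically, the function $\chi=\psi/\bar\psi$ would satisfy $e^{4\pi ik_1}\chi(t+\alpha_1)=\chi(t)$. This forces $2k_1\in\Z+\Z\alpha_1$, contrary to \eqref{eq:dio}. So $\omega$, being analytic, has finitely many zeros.

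Give a sign to each black vertex. A triangle then has either no side joining opposite signs, in which case we call it monochromatic, or exactly two. Counting such sides in two ways gives the following.
\begin{itemize}
\item[(a)] In a box of side $R$, the numbers of monochromatic up and down triangles differ by $O(R)$.
\item[(b)] Among the triangles meeting a finite set $Z$, the difference of these two numbers depends only on the signs outside $Z$.
\end{itemize}

Take $\theta$ and $\lambda\in\mathbb S^1$ uniform and independent, and let $f=\Re(\lambda\Psi)$. This is a stationary null vector which almost surely has no zero, so no up triangle is monochromatic. By (a) and stationarity, almost surely no down triangle is monochromatic either. By continuity there is no $(\theta,\lambda)$ for which $f>0$ on a triangle. Thus $0$ is in the convex hull of the values of $\Psi$ on every triangle. If the three wedges of a down triangle are non-zero, they therefore have the same sign. It follows that $\omega(t)$ and $\omega(t+\alpha_1)$ have the same sign for almost every $t$. By ergodicity we may assume $\omega\ge0$.

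Suppose that $\omega(\theta)=0$. For a suitable $\lambda$, the function $f=\Re(\lambda\Psi)$ vanishes on the up triangle at $0$. Let $Z$ be the connected component of $\{f=0\}$ containing it. If $f$ vanishes on a side, it vanishes on the up triangle of that side, and so does $\omega$. Since $x\mapsto\theta+\alpha\cdot x$ is injective, this happens for finitely many triangles. Hence $Z$ is finite.

Let $\Delta$ be a down triangle with two vertices in $Z$. Changing the sign of $\lambda$ if needed, $f\ge0$ on $\Delta$. A real null vector of $K$ can be prescribed freely on one horizontal row and at one vertex of each lower row. So there is a null vector $f'$ that is positive on $\Delta$ and has no zero in $Z$. For small $t>0$, the signs of $f+tf'$ make $\Delta$ monochromatic, and no up triangle meeting $Z$ is monochromatic. On the other hand, for generic $(\theta',\lambda')$ near $(\theta,\lambda)$, the signs of $\Re(\lambda'\Psi)$ make no triangle monochromatic. Both patterns agree with $f$ on the neighbours of $Z$, contradicting (b). Hence $\omega>0$ on $\T$.
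\end{proof}

By the symmetry $x\to-x$, the lemma also applies to $\Psi^*$ on the triangular lattice of white vertices.

\subsection{Almost linearity}

\begin{notation}
Let $T$ and $\mathcal O$ be the primitives of the flows
\[
\eta_j(x)=\Psi^*(x)K_j(x)\Psi(x+e_j),\qquad\tilde\eta_j(x)=\Psi^*(x)K_j(x)\bar\Psi(x+e_j).
\]
In the terminology of \cite{CLR} they are a t-embedding and its origami map. Let $m_j$ be the mean of the almost periodic function $\eta_j$, and let $\ell(x)=m_2x_1-m_1x_2$.
\end{notation}

\begin{proposition}\label{prop:linear}
After possibly replacing $\Psi^*$ by its conjugate, the two waves can be written with the same momentum, and $m_1\wedge m_2>0$. The functions $\eta_j-m_j$ and $\tilde\eta_j$ are discrete $e_1$-derivatives of bounded functions, and $T-\ell$ and $\mathcal O$ are bounded. All bounds are uniform in $\theta$.
\end{proposition}

\begin{proof}
The three faces around a vertex are mapped by $T$ to a triangle whose sides are the values of $\eta$. By Lemma \ref{lem:pos}, $T$ preserves the orientation of all triangles around white vertices, and their areas are bounded below. By the same lemma for $\Psi^*$, the same is true around black vertices for one of $\Psi^*$ and its conjugate. Conjugating $\Psi^*$ does not affect the orientation of the white triangles.

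The function $T$ is Lipschitz and, by almost periodicity, $T(x)=\ell(x)+o(|x|)$. By Stokes' formula, the signed area of the image of a box of side $R$ is $(m_1\wedge m_2)R^2+o(R^2)$. Therefore $m_1\wedge m_2>0$. In particular $\eta_1$ has non-zero mean, which is possible only if the two momenta differ by an element of $\Z\alpha+\Z^2$. We absorb this difference in $\psi^*$.

Now $\eta_j-m_j$ and $e^{4\pi ik\cdot x}\tilde\eta_j$ are analytic functions of $\theta+\alpha\cdot x$, the first with mean zero. We can invert the discrete $e_1$-derivative on their Fourier series. The divisors are comparable to $\|n\alpha_1\|$, $n\neq0$, and to $\|n\alpha_1-2k_1\|$, so they are bounded below polynomially. This gives bounded functions with the same $e_1$-increments as $T-\ell$ and $\mathcal O$. After subtracting them, the remaining $e_2$-increments are series of the same two forms which are invariant under $e_1$, and hence vanish.
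\end{proof}

\section{Inverse Kasteleyn matrix}\label{sec:inverse}

\subsection{Elliptic estimates}

In this subsection we only use that $K\Psi=0$, that the weights and $|\Psi|$ are bounded above and below, and the inequality of Lemma \ref{lem:pos}. Constants depend only on these bounds.

\begin{notation}
Let $f$ be a real function on black vertices. For each side $e$ there is a unique $\Phi_e\in\C$ such that $f=2\Re(\Phi_e\Psi)$ at both ends of $e$. We write $\Phi(x)$ for its value on the side $\{x,x+e_1\}$ and call $\Phi$ the \emph{envelope} of $f$. Note that $|f(x)|\le C|\Phi(x)|\le C'(|f(x)|+|f(x+e_1)|)$.
\end{notation}

The first estimate below compares the operators attached to the two kinds of triangles, an idea that goes back to \cite{DN}.

\begin{lemma}\label{lem:elliptic}
There is $\gamma_1\in(0,1)$ such that the following holds.
\begin{enumerate}
\item If $f$ has finite support, then $\|\nabla\Phi\|_2\le C\|Kf\|_2$.
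\item If $Kf=0$ and $|\Phi|\le1$ in the ball of radius $R$ around $x$, then in the ball of radius $R/2$ we have $\sum|\nabla\Phi|^2\le C$ and $|\Phi(x')-\Phi(x)|\le C(|x'-x|/R)^{\gamma_1}$.
\item If $Kf=\delta_0$ and $f\to0$ at infinity, then $|\Phi(x)|\le C(1+|x|)^{-\gamma_1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Label the vertices of a triangle $0,1,2$ counterclockwise, and let $\sum\lambda_i\Psi_i=0$ with $\lambda_i>0$ of order one. The difference $\Phi_{12}-\Phi_{01}$ is a real multiple of $i\bar\Psi_1$, and similarly at the other vertices. So the triangle $(\Phi_{01},\Phi_{12},\Phi_{20})$ has sides $ti\lambda_1\bar\Psi_1$, $ti\lambda_2\bar\Psi_2$, $ti\lambda_0\bar\Psi_0$ for a real $t$, and $|t|$ is comparable to $|\sum\lambda_if_i|$. Its signed area is $-\frac12t^2\lambda_1\lambda_2\,\Psi_1\wedge\Psi_2$. This is comparable to $-t^2$ for up triangles and to $+t^2$ for down triangles.

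The sum of all these areas is zero. Indeed, for the six sides at a vertex $y$ we can write $\Phi_e=(f(y)/2+is_e)/\Psi(y)$ with $s_e$ real. Then $\Phi_e\wedge\Phi_{e'}=f(y)(s_{e'}-s_e)/2|\Psi(y)|^2$, which telescopes around $y$. Hence the sum of $t^2$ over down triangles is comparable to its sum over up triangles, that is, to $\|Kf\|_2^2$. This proves (1).

Apply (1) to $\chi\cdot(f-2\Re(\Phi_0\Psi))$, with $\chi$ a cut-off function and $\Phi_0$ a constant. Up to enlarging the sets of summation by a bounded distance, we get
\begin{equation}\label{eq:cacc}
\sum_{\chi=1}|\nabla\Phi|^2\le C\sum|\chi Kf|^2+C\sum|\nabla\chi|^2|\Phi-\Phi_0|^2 .
\end{equation}
With $\Phi_0=0$ this gives the first bound in (2). Next take for $\Phi_0$ the mean of $\Phi$ on an annulus. Poincar\'e's inequality shows that the energy $\sum|\nabla\Phi|^2$ in a ball of radius $r$ is at most $C$ times the energy in the annulus of radii $r$ and $4r$. So the energy shrinks by a fixed factor when the radius is divided by $4$. The H\"older bound follows by comparing the means of $\Phi$ on successive balls.

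In (3), \eqref{eq:cacc} with $\Phi_0=0$ and a cut-off at radius $R\to\infty$ gives $\|\nabla\Phi\|_2\le C$. Now use a cut-off that vanishes on the ball of radius $r$, equals $1$ from radius $2r$ on, and is brought back to $0$ near infinity on a logarithmic scale. As $\Phi$ is bounded, the last part costs arbitrarily little. The same argument as before bounds the energy outside radius $r$ by $Cr^{-2\gamma_1}$, after decreasing $\gamma_1$. So $\Phi$ oscillates by at most $Cr^{-\gamma_1}$ on the annulus of radii $r$ and $4r$. Since $\Phi\to0$, the claim follows.
\end{proof}

By (2), a bounded null vector has constant envelope. This gives the uniqueness in Theorem \ref{thm:main}(1).

\subsection{Periodic approximation}\label{sec:periodic}

We use the following facts about positive weights that are periodic under $L\Z^2$. Let $P$ be the characteristic polynomial of $K$, and define $\nu_0$ and $F$ as before, averaging over a period instead of over $\theta$. Then $F$ is the normalised Ronkin function of $P$.
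\begin{itemize}
\item[(P1)] $F$ is the free energy per white vertex on large tori \cite{KOS}. In particular it is $1$-Lipschitz with respect to the logarithms of the weights, in the uniform norm.
\item[(P2)] $P$ defines a Harnack curve \cite{KOS}. Consequently the Monge--Amp\`ere measure $U\mapsto|\partial F(U)|$ is at most $\pi^{-2}$ times Lebesgue measure \cite{MR}.
\item[(P3)] If $P$ has a non-real zero on the unit torus, then $K$ has a right inverse tending to $0$ at infinity, given by Fourier inversion. With this inverse, \eqref{eq:det} defines a Gibbs measure of slope $\nabla F(B)$ \cite{KOS}.
\end{itemize}

Let $\alpha'\in\Q^2$ tend to $\alpha$. Keep $a_0'=a_0$ and define real functions $a_1',a_2'$ by
\[
\sum_je^{B_j+2\pi ik_j}a_j'(t)\,\psi(t+\alpha_j')=0 .
\]
By Lemma \ref{lem:pos}, for $\alpha'$ near $\alpha$ this has a unique solution, and $a_j'\to a_j$ uniformly. The periodic matrix $K'$ with data $(a',\alpha')$ annihilates $e^{2\pi ik\cdot x}\psi(\theta+\alpha'\cdot x)$. So Lemma \ref{lem:elliptic} applies to $K'$ with uniform constants. Since $k_1$ is irrational, so does (P3). We obtain inverses $G'$ with $|G'(x,y)|\le C(1+|x-y|)^{-\gamma_1}$, and Gibbs measures $\mu'_\theta$.

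Any subsequential limit of $G'$ is a right inverse of $K$ with the same bound. By uniqueness, $G'$ converges to a matrix $G$. For the same reason the convergence of each entry is uniform in $\theta$, $G$ is continuous in $\theta$, and translating $G$ by $x$ amounts to adding $\alpha\cdot x$ to $\theta$. The measures $\mu_\theta'$ converge to a Gibbs measure $\mu_\theta$ satisfying \eqref{eq:det}. By equidistribution, $\mu_\theta$ has slope
\[
s_j(B)=\int_\T\mu_t\bigl((0,j)\in\mathcal D\bigr)\td t ,
\]
and the slope of $\mu'_\theta$ tends to $s(B)$.

\subsection{Asymptotics}

We now prove \eqref{eq:G} with $\gamma=\gamma_1/2$. We may take $y=0$. Let $f=G(\cdot,0)$, with envelope $\Phi$. Suppose that $|\Phi(x)|\le C(1+|x|)^{-\beta}$ for some $\beta\in(0,1]$; we know this for $\beta=\gamma_1$. By Lemma \ref{lem:elliptic}(2), the $\ell^2$ norm of $\nabla\Phi$ on the annulus of radii $r$ and $2r$ is $O(r^{-\beta})$.

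Let $\varphi$ be smooth with $\nabla^j\varphi=O(|x|^{-1-j})$ for $j\le2$. From $Kf=\delta_0$ and $K^T\Psi^*=0$ we get
\[
\varphi(0)\Psi^*(0)=\sum_y\sum_{j=1,2}\bigl(\varphi(y-e_j)-\varphi(y)\bigr)\bigl(\Phi(y)\eta_j(y-e_j)+\bar\Phi(y)\tilde\eta_j(y-e_j)\bigr).
\]
Put $\mathcal L=m_1\partial_1+m_2\partial_2$. Summing by parts with Proposition \ref{prop:linear},
\begin{equation}\label{eq:hom}
\varphi(0)\Psi^*(0)=-\sum_y\Phi(y)\mathcal L\varphi(y)+O\Bigl(\sum|\nabla\varphi||\nabla\Phi|+|\nabla^2\varphi||\Phi|\Bigr),
\end{equation}
where derivatives of $\varphi$ in the error are maximised over bounded neighbourhoods.

As $m_1\wedge m_2>0$, the operator $\mathcal L$ is a Cauchy--Riemann operator with fundamental solution $E=i/(2\pi\ell)$. Fix $x$ with $R=|x|$ large, let $\chi$ be a mollifier of width $\sqrt R$, and take $\varphi(y)=(E*\chi)(x-y)$. Then $\mathcal L\varphi(y)=-\chi(x-y)$ and $|\nabla^j\varphi(y)|\le C(\sqrt R+|x-y|)^{-1-j}$.

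The left side of \eqref{eq:hom} is $\Psi^*(0)E(x)+O(R^{-3/2})$. The main term on the right is $\Phi(x)+O(R^{-\beta-\gamma_1/2})$, by Lemma \ref{lem:elliptic}(2). To bound the error, use Cauchy--Schwarz on dyadic annuli. Those of radius $r\in[\sqrt R,R/2]$ around $x$ contribute $O(R^{-\beta}/r)$ each, and the central ball contributes $O(R^{-\beta-1/2})$. The rest of the plane contributes $O(R^{-1-\beta}\log R)$. Hence
\begin{equation}\label{eq:env}
\Phi(x)=\frac{i\Psi^*(0)}{2\pi\ell(x)}+O(|x|^{-\beta-\gamma_1/2}).
\end{equation}
We may therefore replace $\beta$ by $\min(1,\beta+\gamma_1/2)$. After finitely many steps \eqref{eq:env} holds with $\beta=1$, and $f=2\Re(\Phi\Psi)$ gives \eqref{eq:G}.

\subsection{Identification of the slopes}\label{sec:slopes}

Fix $\alpha$ such that Proposition \ref{prop:bloch} holds for almost every $B$. Call $B$ \emph{gapped} in the first case of that proposition and \emph{liquid} in the second.

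\begin{proposition}
At every liquid field, $s(B)\in\partial F(B)$. Almost every $s\in\mathcal N$ equals $s(B)$ for some liquid $B$.
\end{proposition}

\begin{proof}
Fix $\theta$ and let $F^{\alpha'}$ be the free energy for the data $(a,\alpha')$, with $\alpha'\in\Q^2$. We first show that $F^{\alpha'}\to F$ as $\alpha'\to\alpha$. The spectral measures converge weakly to $\nu_0$, since their moments converge, so only their mass near $0$ needs control.

If $B$ is gapped, $K$ is bounded below uniformly in the phase. On any box of fixed size, the periodic matrix is uniformly close to $K$ at some phase. A partition of unity at a large fixed scale shows that it too is bounded below, uniformly for $\alpha'$ near $\alpha$. So $F^{\alpha'}(B)\to F(B)$.

If $B$ is liquid, we use the matrices $K'$ of Section \ref{sec:periodic}. By (P1) their free energies $F'$ satisfy $F'-F^{\alpha'}\to0$, uniformly in the field. Consider a space of real functions supported in a square $\Lambda$ on which $\|K'f\|_2^2\le t\|f\|_2^2$. By Lemma \ref{lem:elliptic}(1), the map $f\mapsto\Phi$ embeds it in a space on which $\|\nabla\Phi\|_2^2\le Ct\|\Phi\|_2^2$. Counting eigenvalues of the Dirichlet Laplacian, its dimension is at most $Ct|\Lambda|$. So the spectral measure of $K'^*K'$ gives mass at most $Ct$ to $[0,t)$. The logarithm is then uniformly integrable, and $F'(B)\to F(B)$.

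Thus the convex functions $F^{\alpha'}$ converge to $F$ almost everywhere, hence locally uniformly. At a liquid field we also get $F'\to F$ locally uniformly, and $\nabla F'(B)\to s(B)$ by (P3). This gives $s(B)\in\partial F(B)$. Monge--Amp\`ere measures converge weakly under locally uniform convergence of convex functions. So (P2) passes to the limit, and $\partial F$ maps null sets to null sets.

The gapped fields form an open set. On it the inverse of $K$ decays exponentially, and $\partial_jF=\int K_j(0)K^{-1}(e_j,0)\td\theta$. Adding a small $b$ to $B$ conjugates both $K$ and $K^{-1}$ by $e^{b\cdot x}$, which leaves this expression unchanged. Hence $\nabla F$ takes countably many values on gapped fields.

By Lemma \ref{lem:sub}, $\partial F(\R^2)$ contains the interior of $\mathcal N$. Almost every $B$ is a point of differentiability of $F$ and is gapped or liquid. So almost every $s$ equals $\nabla F(B)=s(B)$ for a liquid $B$.
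\end{proof}

Points (1) and (2) of Theorem \ref{thm:main} are now proved.

\section{Central limit theorems}\label{sec:clt}

\subsection{The height function}

We follow the moment method of \cite{Ken01}. Write $\bar h=h-\E h$, and recall that $|G(x,y)|\le C(1+|x-y|)^{-1}$.

\begin{lemma}\label{lem:moments}
For every $n$, $\|\bar h(x)-\bar h(y)\|_{L^n}\le C_n\log(2+|x-y|)$.
\end{lemma}

\begin{proof}
Let $n$ be even and $Y=\bar h(x)-\bar h(y)$. Join $x$ to $y$ by $n$ paths of faces, the $i$-th following two segments through the point at height $i|x-y|$ on the perpendicular bisector. Let $r(e)$ be the distance from an edge $e$ to $\{x,y\}$, and discard the edges with $r(e)$ below a large constant. Along the $i$-th path $Y=Y_i+O(1)$, where $Y_i$ is a signed sum of centred edge indicators. Edges $e,e'$ on different paths are at distance at least $c\sqrt{r(e)r(e')}$.

By \eqref{eq:det}, the mean of a product of centred indicators of distinct edges $e_1,\dots,e_n$ is the same determinant with zero diagonal. It is therefore at most $C\prod r(e_i)^{-1}$. Summing gives $|\E\prod Y_i|\le C\log^n(2+|x-y|)$. Since $\E\prod Y_i=\E Y^n+O(1+\E|Y|^{n-1})$, the lemma follows.
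\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
Let $\chi\in C_c^\infty(\R^2)$ have integral $1$. Up to an error tending to $0$ in every $L^n$, the variable in the statement equals
\[
R^{-4}\sum_{x,y}\varphi(x/R)\chi(y/R)\bigl(\bar h(x)-\bar h(y)\bigr).
\]
Its $n$-th cumulant, $n\ge2$, is a weighted average of the joint cumulants of $h(x_i)-h(y_i)$, $1\le i\le n$. Let $\sigma=R^{-\beta}$, with $\beta>0$ small. By Lemma \ref{lem:moments}, the tuples in which two of the $2n$ points are closer than $\sigma R$ contribute $O(\sigma^2\log^nR)=o(1)$.

For any other tuple, the $x_i$ can be joined to the $y_i$ by paths of length $O(R/\sigma)$ at mutual distance at least $c\sigma R$. To see this, choose axes in which the first coordinates of the points are $c\sigma R$ apart. A piecewise linear shear with Lipschitz constant $O(1/\sigma)$ moves $x_i,y_i$ to the heights $(2i-1)R$ and $2iR$. A second shear, with bounded constant, moves them to the vertical axis. Pull back the $n$ vertical segments.

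For distinct edges $e_i$ with ends $w_i,b_i$ and weights $K(e_i)$, \eqref{eq:det} shows that the joint cumulant of the indicators is $(-1)^{n-1}\sum_\varpi\prod_iK(e_i)G(b_i,w_{\varpi(i)})$, the sum being over $n$-cycles $\varpi$. We sum this along the paths and insert \eqref{eq:G} in the form
\[
G(b,w)=\frac i{2\pi}\frac{\Psi(b)\Psi^*(w)}{\ell(b-w)}+\text{complex conjugate}+O(|b-w|^{-1-\gamma}).
\]
The error terms add up to $O(\sigma^{-C}R^{-\gamma})$. In each main term, every edge carries a factor $\eta$, $\tilde\eta$, or the conjugate of one of them. Since $T-\ell$ and $\mathcal O$ are bounded, summation by parts replaces $\eta$ by $\mathrm d\ell$ and $\tilde\eta$ by $0$, with an error $O(\sigma^{-C}R^{-1})$. Only two terms contain no $\tilde\eta$ or conjugate of it. For $\beta$ small enough, the joint cumulant is thus, uniformly,
\[
(-1)^{n-1}\,2\Re\Bigl[\Bigl(\frac i{2\pi}\Bigr)^n\int\!\cdots\!\int\sum_\varpi\prod_i\frac{\mathrm dz_i}{z_i-z_{\varpi(i)}}\Bigr]+o(1),
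\]
with $z_i$ running from $\ell(y_i)$ to $\ell(x_i)$.

For $n\ge3$ the sum over $\varpi$ vanishes identically. Indeed, inserting $z_n$ between $z_i$ and $z_j$ in an $(n-1)$-cycle multiplies its product by $(z_i-z_n)^{-1}-(z_j-z_n)^{-1}$, and these factors telescope. For $n=2$ we get
\[
-\frac1{2\pi^2}\log\Bigl|\frac{\ell(x_1-x_2)\,\ell(y_1-y_2)}{\ell(x_1-y_2)\,\ell(y_1-x_2)}\Bigr| .
\]
Averaging and using $\int\varphi=0$ gives the stated variance. All cumulants converge to those of the Gaussian law, which proves the claim.
\end{proof}

\subsection{The random walk}

As in \cite{Las}, the covariance is identified by means of the harmonic function that $G$ provides.

\begin{proof}[Proof of Theorem \ref{thm:main}(4)]
Up to a constant, $\Gamma=(\lambda T+\bar\lambda\bar{\mathcal O})/2$, so $\Gamma-\lambda\ell/2$ is bounded. Consider a face and one of its black vertices. The face is the middle point of the corresponding segment exactly when $g$ has the same sign at the two white vertices of the face adjacent to that black vertex. By Lemma \ref{lem:pos} for $\Psi^*$, the three white vertices of a face do not all have the same sign. So exactly one pair does, and the walk is well defined.

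The martingale $\Gamma(X_{Rt})/\sqrt R$ has jumps $O(R^{-1/2})$, and the trace of its predictable bracket is $t$. The family is therefore tight, and any limit $Z$ is a continuous martingale with $Z_0=0$ and $\langle Z,\bar Z\rangle_t=t$.

Fix a white vertex $y$. Away from $y$, the function $g(x)K_j(x)G(x+e_j,y)$ is a flow. Let $u$ be its primitive in a ball around $0$ of radius $|y|/2$. On each segment $u$ is an affine function of $\Gamma$, so $u(X_t)$ is a martingale until the walk nears the boundary of the ball. The flow equals $\Re(\lambda\Phi\eta+\lambda\bar\Phi\tilde\eta)$, where $\Phi$ is the envelope of $G(\cdot,y)$. By \eqref{eq:env}, Proposition \ref{prop:linear} and summation by parts,
\[
u(x)=\frac1{2\pi}\Re\bigl(i\lambda\Psi^*(y)\log\ell(x-y)\bigr)+\text{constant}+O(|y|^{-\gamma}).
\]
The numbers $\Psi^*(y)$ and $\Psi^*(y-e_1)$ are uniformly independent over $\R$. Using both vertices, we see that the real and imaginary parts of $\log\ell(X_t-y)$ are within $O(|y|^{-\gamma})$ of martingales.

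Take $y$ of order $\sqrt R$ and pass to the limit. For every $z\ne0$, the process $\log(Z_t-z)$ is a martingale until $Z$ leaves a disc of radius $c|z|$ around $0$. Since $z$ can be arbitrarily large, It\^o's formula gives $\langle Z,Z\rangle=0$. By L\'evy's characterisation, $Z$ is a Brownian motion of covariance $\frac12\mathrm{Id}$.
\end{proof}

\end{document}
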